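\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newcommand{\m}{\mathfrak m}
\newcommand{\uu}{\mathfrak u}
\newcommand{\s}{\mathfrak s}
\newcommand{\cG}{\mathcal G}
\newcommand{\cX}{\mathcal X}
\newcommand{\bS}{\mathbb S}
\newcommand{\eps}{\varepsilon}
\newcommand{\tht}{\vartheta}

\title{Scaling limits of random maps on arbitrary closed surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S$ be a closed surface, orientable or not. We consider random maps on $S$ with regular critical Boltzmann weights, conditioned to have $n$ vertices, $n$ edges or $n$ faces. This includes uniform $p$-angulations for every $p\ge3$, bipartite or not, and uniform maps with $n$ edges. We show that these maps, with distances divided by a constant times $n^{1/4}$, converge in distribution for the Gromov--Hausdorff--Prokhorov topology. No extraction is needed, the law of the limit depends only on $S$, and the limit is almost surely homeomorphic to $S$.
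\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

This work concerns the large scale geometry of random maps on a closed connected surface $S$. A \emph{map} on $S$ is a finite graph, with loops and multiple edges allowed, drawn on $S$ so that every face is an open disk. Maps that differ by a homeomorphism are identified. All our maps are \emph{rooted}: one corner is distinguished and oriented. We give the vertex set $V(\m)$ of a map $\m$ the graph distance $d_\m$ and the uniform probability measure $\nu_\m$.

The case of the sphere is well understood. Le Gall \cite{LG07} studied the subsequential scaling limits of uniform quadrangulations, and Le Gall and Paulin \cite{LGP} showed that they are spheres. Le Gall \cite{LG13} and Miermont \cite{Mie13} then proved that the limit is unique. The same limit has since been obtained for many other models; see for instance \cite{LG13,BJM,AA,Mar}.

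For orientable surfaces of positive genus, Bettinelli \cite{B10,B12} proved that uniform bipartite quadrangulations have subsequential limits and that these are homeomorphic to the surface. Bettinelli and Miermont \cite{BM} removed the extraction, and also treated surfaces with a boundary. Universality of the limit is conjectured in \cite[Section 1.2]{B12} and \cite[Chapter 6]{BM}. Subsequential limits of essentially simple triangulations of the torus were obtained in \cite{BHL}.

Less is known for nonorientable surfaces. Chapuy and Do\l\k{e}ga \cite{CD} encoded their bipartite quadrangulations by labeled one-face maps, and deduced the convergence of the radius and of the profile. They announced a joint work with Bettinelli on Gromov--Hausdorff limits, which to our knowledge has not appeared. Bettinelli \cite{B22} extended their bijection to all maps. Beyond triangulations and quadrangulations, however, the labels of his encoding objects obey global constraints.

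\subsection{Main results}

The strongest result available so far for closed surfaces of positive genus is the following. We will not use it.

\begin{prop}[\cite{B12,BM}]\label{known}
Let $S$ be orientable. A uniform bipartite quadrangulation of $S$ with $n$ faces, with distances divided by $(8n/9)^{1/4}$, converges in distribution for the Gromov--Hausdorff--Prokhorov topology. The limit is a.s.\ homeomorphic to $S$.
\end{prop}

We show that the surface need not be orientable, and that the maps need be neither bipartite nor quadrangulations. Let $q=(q_p)_{p\ge1}$ be nonnegative numbers. The \emph{weight} of a map is the product of $q_{\deg f}$ over its faces $f$. We fix a notion of \emph{size}: the number of vertices, of edges or of faces. We let $\m_n$ be a map on $S$ of size $n$, chosen with probability proportional to its weight. Throughout, $n$ ranges over the sizes of the maps of positive weight. We assume that $q$ is \emph{regular critical}, a standard condition recalled in Definition~\ref{rc}.

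\begin{theorem}\label{main}
For every closed connected surface $S$, there is a random compact metric measure space $\cX_S$, almost surely homeomorphic to $S$, with the following property. For every regular critical $q$ and each notion of size, there is a constant $c>0$, independent of $S$, such that
\[
\Big(V(\m_n),\frac{d_{\m_n}}{c\,n^{1/4}},\nu_{\m_n}\Big)\xrightarrow[n\to\infty]{(d)}\cX_S
\]
for the Gromov--Hausdorff--Prokhorov topology. If $q_p=0$ for all odd $p$, the same convergence holds when $\m_n$ is conditioned to be bipartite.
\end{theorem}

In particular, the theorem applies to uniform $p$-angulations for every $p\ge3$, to uniform maps with $n$ edges, and to uniform bipartite maps with $n$ edges. For orientable $S$, the space $\cX_S$ is necessarily the limit in Proposition~\ref{known}. We do not treat surfaces with a boundary, nor weights without exponential moments.

The proof has two new ingredients. The first is an encoding of all maps on all surfaces by objects with \emph{local} constraints. It is a variant of the Bouttier--Di Francesco--Guitter bijection \cite{BDG}. As in \cite{CD,B22}, it requires orienting certain level loops; we do so with fair coins rather than with a global rule. The second ingredient is a comparison with the planar case that works near all but countably many points of the limit. Comparing a surface with planar pieces is also the strategy of \cite{BM}, but their gluing of finitely many pieces relies on a global orientation.

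Several other ideas are borrowed. We use the schemes of Chapuy, Marcus and Schaeffer \cite{CMS}, Aldous's subtrees spanned by random vertices \cite{Ald}, Le Gall's re-rooting argument \cite{LG13}, and the approach of Le Gall and Paulin \cite{LGP} through laminations. Random subtrees are used in a similar way in \cite{AA} to control a reordering of labeled trees.

In Section~\ref{prel}, we present the encoding and its scaling limit, and reduce Theorem~\ref{main} to the case of bipartite quadrangulations. In Section~\ref{pieces}, we cut these into planar pieces. Section~\ref{topo} identifies the topology of the limit and Section~\ref{ident} its metric. The counting and tightness estimates stated in Section~\ref{prel} are proved in Section~\ref{rest}.

\section{Preliminaries}\label{prel}

We set $\beta=2-\chi(S)$, where $\chi$ is the Euler characteristic. Except in the statement of Theorem~\ref{main}, $C$ and $c$ denote positive constants that may change from line to line.

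\subsection{An encoding of maps by mobiles}

Let $\m$ be a map with a distinguished vertex $v^\bullet$. We give each vertex the label $\ell=d_\m(v^\bullet,\cdot)$, and consider labels up to a global additive constant. An edge is \emph{flat} if its two ends have the same label $j$. In the middle of each flat edge, we add a vertex with label $j+1$, called a \emph{flag}. Each face is now a \emph{polygon} whose corner labels form a closed walk with steps $\pm1$. The \emph{degree} of a polygon still means the degree of the original face. Note that $\m$ is bipartite if and only if there are no flags.

Let $j$ be larger than the minimal label of a polygon. A \emph{hill of level $j$} is a maximal arc of corners of this polygon with labels at least $j$. Its two \emph{ends} have label $j$. The hill is a \emph{peak} if it is a single corner, and is \emph{proper} otherwise. Around a vertex other than $v^\bullet$, the edges leading to a smaller label are its \emph{down edges}. The sectors between consecutive down edges are its \emph{gaps}.

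\begin{defi}
A \emph{selection} is a set of corners that consists of one end of each hill and contains exactly one corner of each gap.
\end{defi}

The ends of hills are exactly the first and last corners of gaps. A peak is a whole gap, so it is always selected. The other ends are matched in pairs in two ways, by hills and by gaps. The union of these two matchings is a collection of even cycles, and a selection takes every other corner on each cycle. Hence there are $2^\lambda$ selections, where $\lambda$ is the number of cycles.

\begin{defi}
A \emph{mobile} is a connected surface with boundary made of labeled polygons, labeled disks and possibly twisted bands. Each hill is joined by one band, attached at one of its ends, to a disk whose label is the level of the hill. Disks are of two kinds. A \emph{flag} has exactly two bands, both attached to flag corners of polygons. A \emph{white vertex} has bands attached to the other hills only. The mobile is rooted at an oriented polygon corner that is not a flag corner. It is a mobile \emph{on $S$} if it has a single boundary component and capping this component gives $S$.
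\end{defi}

The ends carrying a band are again called \emph{selected}. The boundary of a mobile on $S$ is its \emph{contour}. Between two polygon sides, the contour meets either an unselected corner or a \emph{disk corner}, that is, a passage along a disk. The labels of these corners form a closed walk with steps $\pm1$, which is the contour of a plane tree $T$. \emph{Zipping} the mobile means gluing the two polygon sides that correspond to each edge of $T$.

For any mobile and any $j$, cut off each proper hill of level $j$ along the chord joining its ends. We call this chord a \emph{base}. Let $\Sigma_j$ be the surface formed by the parts cut off, the polygons with minimal label at least $j$, and the disks with label larger than $j$ together with their bands. A \emph{loop of level $j$} is a boundary component of $\Sigma_j$ that contains a base. The arcs of a loop between consecutive bases are its \emph{passages}. The mobile is \emph{coherent} if every passage has exactly one selected end. Equivalently, every loop can be oriented so that the selected ends are the terminal ends of its bases.

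\begin{prop}\label{bij}
Zipping is a bijection from coherent mobiles on $S$ to pointed maps on $S$ with a selection. Polygons correspond to faces, white vertices to vertices other than $v^\bullet$, and loops to the $\lambda$ cycles above.
\end{prop}

\begin{proof}
Start from a pointed map with a selection. Shrink each face to a polygon, and replace each vertex other than $v^\bullet$ by a disk joined to its selected corners. This embeds a mobile in $S$. Its complement is a thickening of the graph $T$ obtained by splitting every vertex along its selected corners. Selected corners and down edges alternate around a vertex, so every vertex of $T$ other than $v^\bullet$ has exactly one down edge. Hence $T$ is a tree in which labels are heights. The mobile is thus on $S$, zipping it gives the map back, and
\begin{equation}\label{one}
\text{every nonroot vertex of $T$ is visited by exactly one disk corner.}
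\end{equation}

Conversely, zip a mobile on $S$ that satisfies \eqref{one}. Turning around a disk, we see a selected corner, the unselected corners of one vertex of $T$, the next selected corner, and so on. We thus obtain a map on $S$ in which the mobile is embedded as above. Its vertices are the disks and the root of $T$. Each vertex of $T$ but the root has exactly one down edge. Hence labels are distances to the root of $T$, and the selected corners form a selection. A flag yields a vertex of degree $2$, because its two disk corners are leaves of $T$.

Next we check that \eqref{one} is equivalent to coherence. A nonroot vertex of $T$ with label $j$ corresponds to a maximal arc of the contour with labels at least $j$. This arc is either a single disk corner or a concatenation of passages of level $j$. In the second case, its disk corners with label $j$ are the junctions between passages, where both ends are selected, and those extremities of the arc where the passage has a selected end. So there is exactly one such corner if and only if each of these passages has exactly one selected end.

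Finally, a passage of a coherent mobile joins the two extreme corners of a gap, and a base joins the two ends of a hill. The loops are therefore the $\lambda$ cycles.
\end{proof}

A \emph{frame} is a mobile in which we forget to which end of its hill each band is attached. The twist of the band with respect to the polygon is remembered. The forgotten information is the \emph{placement}. Frames obey only local constraints, and the root prevents them from having automorphisms.

\begin{lem}\label{coins}
Given a frame, treat the levels in decreasing order, and orient the loops of each level by independent fair coins. This produces each coherent placement with probability $2^{-\lambda}$, where $\lambda$ is its number of loops. The selected ends of proper hills with distinct levels are independent and uniform.
\end{lem}

\begin{proof}
The surface $\Sigma_j$ depends only on the placement at levels larger than $j$. Given this placement, coherence at level $j$ amounts to a choice of orientation for each loop of level $j$, and each proper hill of level $j$ lies on one such loop.
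\end{proof}

Thus the total weight of the pointed maps in a given class can be computed by summing over frames and tossing coins. We record two metric facts. For corners $c,c'$ of the contour, following $T$ gives
\begin{equation}\label{bound}
d_\m(c,c')\le \ell(c)+\ell(c')-2\max\Big(\min_{[c,c']}\ell,\min_{[c',c]}\ell\Big),
\end{equation}
where $[c,c']$ and $[c',c]$ are the two arcs between $c$ and $c'$. When there are no flags, the edges not incident to $v^\bullet$ correspond to the pairs of disk corners $c,c'$ such that $\ell(c')=\ell(c)-1$ and one of these arcs has no label below $\ell(c')$. We say that the edge \emph{spans} this arc.

\subsection{Decomposition of a frame}\label{dec}

We call $q$ \emph{even} if $q_p=0$ for all odd $p$, and \emph{odd} otherwise. If $q$ is odd, a \emph{block} is a maximal set of polygons connected through flags. If $q$ is even, a block is a single polygon. The \emph{slots} of a block are its hills joined to white vertices. A block is \emph{simple} if it has no cycle when $q$ is odd, and no flag when $q$ is even. In a part of a frame without cycles, we may orient all polygons and disks consistently and forget the twists.

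Let $b(x)$ be the total weight of the oriented simple blocks with a distinguished slot, with an extra factor $x$ for every other slot. For $i\in\{0,1\}$, set
\[
F_i(x,y)=\sum_pq_p\sum x^{\#\{\text{steps }-1\}}\,y^{\#\{\text{steps }0\}},
\]
where the inner sum is over the walks from $0$ to $i$ with $p-1$ steps in $\{-1,0,1\}$. Slots correspond to steps $-1$, so $b(x)=F_1(x,y(x))$, where $y(x)$ is the least nonnegative solution of $y=F_0(x,y)$.

\begin{defi}\label{rc}
The sequence $q$ is \emph{regular critical} if $q_p>0$ for some $p\ge3$, and if there are $x_c,\eps>0$ such that
\[
b(x_c)=1-x_c^{-1},\qquad b'(x_c)=x_c^{-2},
\]
and $b(x_c)$ remains finite when each $q_p$ is replaced by $(1+\eps)^pq_p$.
\end{defi}

This is the condition of \cite{MM,Mie06}, written in terms of white vertices. A direct computation shows that it holds for $q_p=12^{-p/2}$, with $x_c=4/3$ and $y(x_c)=1/\sqrt3$. It also holds for the even sequence $q_{2k}=8^{-k}$, with $x_c=3/2$. These give uniform maps and uniform bipartite maps with $n$ edges.

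Suppose now that only one degree $p\ge3$ has positive weight. Then $b(x)+xb'(x)$ increases from $0$ to $\infty$ on the interval of convergence of $b$. Indeed, $b$ is a monomial if $p$ is even, and $y'$ blows up at the end of this interval if $p$ is odd. Take $x$ with $b(x)+xb'(x)=1$ and multiply $q_p$ by $(x^2b'(x))^{(p-2)/2}$. The result is regular critical, and gives uniform $p$-angulations.

A \emph{planted tree} is a white vertex, entered by one band and carrying a sequence of simple blocks, whose other slots lead recursively to planted trees. Dividing weights by $x_c$ defines a probability on planted trees. Under it, the white vertices form a Galton--Watson tree with offspring generating function $s\mapsto1/(x_c(1-b(x_cs)))$. This law is critical, has exponential moments, and has variance $\tht=2+x_c^3b''(x_c)$.

Let $\cG$ be the graph whose vertices are the white vertices, the blocks and, if $q$ is even, the flags. Its edges are the bands between them. Mark $k\ge2$ white vertices. We call \emph{special} the marks, the root block and the blocks that contain a cycle. Repeatedly erasing the nonspecial vertices of degree $1$ leaves the \emph{reduced graph} $R_k$. Its \emph{nodes} are the special vertices and the vertices of degree at least $3$. They are joined by \emph{chains}.

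We call $R_k$ \emph{generic} if no block has a cycle, the root block and the marks are distinct nodes of degree $1$, and all other nodes have degree $3$. For a mobile on $S$, replacing each chain by an edge then gives a \emph{$k$-scheme}. This is a one-face map on $S$ with leaves numbered $0,\dots,k$, rooted at leaf $0$, whose other vertices have degree $3$. It has $3\beta+2k-1$ edges.

An \emph{ordinary chain} alternates between simple blocks and white vertices. A \emph{link} of such a chain is a block with an entrance slot and an exit slot, followed by a white vertex with its two sequences of erased blocks. The remaining slots of these blocks are \emph{free}, and each carries a planted tree. With a factor $x_c$ per free slot, the total weight of links is $b'(x_c)(1-b(x_c))^{-2}=1$. Under this probability, the number of free slots has mean $\tht$. The difference $X$ between the exit and entrance levels has exponential moments. It is symmetric, as one sees by exchanging the two slots. Blocks with one or two polygons show that $X$ takes the values $0$ and $1$ with positive probability. We let $v$ be its variance.

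If $q$ is even, every polygon has an even number of flags, so all flags lie on cycles of $\cG$. A chain that is not ordinary is then a \emph{flag chain}. Its links are polygons with an entrance flag, an exit flag and no other flag, and all their slots are free.

\begin{lem}\label{flag}
If $q$ is even, the links of flag chains have total weight $1$. Their mean number $\tht'$ of free slots and the variance $v'$ of their label increment satisfy $v'/\tht'=v/\tht$.
\end{lem}

We give length $\tht/2$ to the edges of $\cG$ at white vertices, and length $\tht'/2$ to those at flags.

\subsection{Scaling limits}

Let $\uu_n$ be the mobile of $\m_n$, pointed at a uniform vertex and given a uniform selection. If $q$ is even, everything below also holds for $\m_n$ conditioned to be bipartite.

From now on, a \emph{corner} is a corner of the contour that is not at a flag. It has a label, a vertex in $\m_n$, and a position in $\cG$, namely its white vertex or its block. We run along the contour from the root. A corner at a white vertex $w$ lasts a time $1/((|V(\m_n)|-1)\deg w)$, where $\deg w$ is the number of bands at $w$. The other corners last no time. The contour is thereby parametrized by the circle $\bS=\mathbb R/\mathbb Z$, and a uniform time gives a uniform white vertex. The marks are given by independent uniform times $U_1,U_2,\dots$

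We will see that $|V(\m_n)|/n$ tends to a constant $\mu>0$. With $\gamma=(4v^2/\tht)^{1/4}$, we define the following functions of one or two corners:
\[
Z_n=\frac{\ell-\ell(\text{root})}{\gamma(\mu n)^{1/4}},\qquad
\delta_n=\frac{d_\cG}{2\sqrt{\tht\mu n}},\qquad
D_n=\frac{d_{\m_n}}{\gamma(\mu n)^{1/4}}.
\]
Convergence toward a continuous function on $\bS$ or $\bS^2$ means uniform convergence over all corners, each corner being identified with its time. We write $p_\sigma$ for the centered Gaussian density with variance $\sigma$.

\begin{prop}\label{red}
There is $\mu>0$ such that $|V(\m_n)|/n\to\mu$ in probability. For every $k\ge2$, with probability tending to $1$, all blocks have total degree at most $\log^2n$ and $R_k$ is generic. The $k$-scheme $\s$, its $\delta_n$-lengths $(\sigma_e)$ and the values $(l_a)$ of $Z_n$ at its vertices converge in law. The limit is the probability proportional to
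\begin{equation}\label{law}
L\,e^{-2L^2}\prod_ep_{\sigma_e}(l_{e^+}-l_{e^-})\prod_ed\sigma_e\prod_{a\ne0}dl_a,
\qquad L=\sum_e\sigma_e,\quad l_0=0,
\end{equation}
on each $k$-scheme, with the same constant for all of them. Jointly, the labels along the edges converge to conditionally independent Brownian bridges.
\end{prop}

The times $0,U_1,\dots,U_k$ cut the contour into arcs, which we call \emph{$k$-arcs}.

\begin{lem}\label{tight}
\textup{(i)} For every $\eps>0$, the probability that some $k$-arc has $\delta_n$-diameter or $Z_n$-oscillation larger than $\eps$ tends to $0$ as $n\to\infty$ and then $k\to\infty$.

\textup{(ii)} In the limit, the points where the later marks are grafted on $R_k$ are a.s.\ dense in both sides of every edge.
\end{lem}

Lemma~\ref{flag}, Proposition~\ref{red} and Lemma~\ref{tight} are proved in Section~\ref{rest}, independently of Sections~\ref{pieces}--\ref{ident}.

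\begin{prop}\label{cv}
The pair $(Z_n,\delta_n)$ converges in law to a pair $(Z,\delta)$ of continuous functions whose law depends only on $S$. If $S$ is the sphere, then $\delta$ is the tree pseudo-metric of a normalized Brownian excursion and $Z$ is the head of the Brownian snake driven by it.
\end{prop}

\begin{proof}
Lemma~\ref{tight}(i) gives tightness and the continuity of the limits. For any limit, \eqref{law} determines the joint law of the order of $U_1,\dots,U_k$, of the values $Z(U_i)$ and of the distances $\delta(U_i,U_j)$. Letting $k\to\infty$ determines the law of $(Z,\delta)$. For the sphere, \eqref{law} is the law of the subtree of the Brownian tree spanned by the root and $k$ uniform points \cite{Ald,LG05}, with Brownian labels.
\end{proof}

\subsection{Maps seen as quotients of the circle}

For $s,t\in\bS$, set
\[
D^\circ(s,t)=Z(s)+Z(t)-2\max\Big(\min_{[s,t]}Z,\min_{[t,s]}Z\Big).
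\]
We write $s\approx t$ if $\delta(s,t)=0$, and $s\sim t$ if $D^\circ(s,t)=0$. Both are closed equivalence relations. Let $D^*$ be the largest pseudo-metric that is at most $D^\circ$ and vanishes on $\approx$. In other words, $D^*(s,t)$ is the infimum of $\sum_iD^\circ(s_i,t_i)$ over the finite sequences with $s\approx s_1$, $t_i\approx s_{i+1}$ and last term $t_i\approx t$. We define $\cX_S$ as $\bS/\{D^*=0\}$, with the metric $D^*$ and the image of Lebesgue measure.

By \eqref{bound}, the functions $D_n$ are tight. Let $(Z,\delta,D)$ be a subsequential limit of $(Z_n,\delta_n,D_n)$. By Skorokhod's theorem, we may assume that the convergence is almost sure, jointly with that of the reduced graphs.

\begin{lem}\label{reroot}
We have $D\le D^*$. Moreover, $D=D^*$ a.s.\ if and only if
\begin{equation}\label{two}
D^*(U_1,U_2)\overset{(d)}=Z(U_1)-\min Z.
\end{equation}
\end{lem}

\begin{proof}
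By \eqref{bound}, $D\le D^\circ$. Let $s\approx t$, and take $k$ so large that $Z$ oscillates by less than $\eps$ on every $k$-arc. Each $k$-arc runs along whole chains of $R_k$. Corners with times tending to $s$ and $t$ are at $\delta_n$-distance $o(1)$, so they hang from equal or adjacent chains. Their $k$-arcs therefore visit a common node, whose diameter in $\m_n$ is at most $\log^2n$. By \eqref{bound}, $D(s,t)\le4\eps$. Hence $D$ vanishes on $\approx$, and $D\le D^*$.

The rest is Le Gall's re-rooting argument \cite{LG13}. Since $v^\bullet$ is uniform, the distance between the first two marks has asymptotically the same law as the distance from $v^\bullet$ to the first mark. Thus $D(U_1,U_2)$ has the law of $Z(U_1)-\min Z$. As $D\le D^*$, \eqref{two} holds if and only if $D(U_1,U_2)=D^*(U_1,U_2)$ a.s. By continuity, this means $D=D^*$.
\end{proof}

A time $s$ is a \emph{right-increase point} of $Z$ if $Z\ge Z(s)$ on some arc $[s,s+\eps]$. Left-increase points are defined symmetrically, and an \emph{increase point} is a point of either kind. A time whose $\sim$-class is not a singleton is an increase point. We will use the following known facts about the sphere.

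\begin{prop}\label{sphere}
If $S$ is the sphere, then \eqref{two} holds \cite[Corollary 7.3]{LG13}, and almost surely:
\begin{enumerate}
\item[(i)] $D^*(s,t)=0$ if and only if $s\approx t$ or $s\sim t$ \cite[Theorem 3.4]{LG07};
\item[(ii)] the $\approx$-classes have at most three elements, and that of $0$ is a singleton;
\item[(iii)] neither $0$ nor a time with a nontrivial $\approx$-class is an increase point of $Z$ \cite[Lemma 3.2]{LGP};
\item[(iv)] $\cX_S$ is homeomorphic to the sphere \cite{LGP}.
\end{enumerate}
\end{prop}

For the time $0$, item (iii) holds because the labels along a branch issued from the root form a Brownian motion. The next three sections prove the following statement.

\begin{theorem}\label{quad}
Suppose that $S$ is not the sphere and that $\m_n$ is a uniform bipartite quadrangulation with $n$ faces. Then, almost surely, $D=D^*$ and $\cX_S$ is homeomorphic to $S$.
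\end{theorem}

\begin{proof}[Proof of Theorem~\ref{main}]
By Proposition~\ref{sphere}, Theorem~\ref{quad} and Lemma~\ref{reroot}, for every $S$, identity \eqref{two} holds and $\cX_S$ is a.s.\ homeomorphic to $S$. These two properties concern only the law of $(Z,\delta)$, which does not depend on the model. Lemma~\ref{reroot} then gives $D=D^*$ for every model and every subsequential limit. So $D_n$ converges in law to $D^*$. Lebesgue measure on $\bS$ projects to the uniform measure on $V(\m_n)\setminus\{v^\bullet\}$, and the Gromov--Hausdorff--Prokhorov convergence follows, with $c=\gamma\mu^{1/4}$.
\end{proof}

\section{Planar pieces}\label{pieces}

Until the end of Section~\ref{ident}, we work in the setting of Theorem~\ref{quad}, with $q_4=1/12$. Every polygon has two bands. The placement therefore affects neither the boundary components of the mobile nor its loops. The frame of $\uu_n$ is uniform, and is simply a labeled one-face map as in \cite{CMS,CD}. Given the frame, the loops are oriented by independent fair coins.

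For a finite set $A$ of at least two indices, let $R_A$ be the reduced graph for the marks $(U_a)_{a\in A}$. It has the law of $R_{|A|}$. We call $A$ \emph{admissible} if, in the limit, every edge of $R_A$ has two distinct ends. By Lemma~\ref{tight}(ii), every finite set is contained in an admissible one.

Consider an edge of $R_A$ with distinct ends. Its \emph{piece} consists of the polygons of its chain, the white vertices adjacent to them, and everything that hangs from the white vertices lying between two of these polygons. The piece is a plane frame with two distinguished white vertices of degree $1$, its \emph{extremities}. We root it next to one of them. Let $\mathbb P_m$ be the law of the mobile of a uniform plane quadrangulation with $m$ faces.

\begin{lem}\label{dom}
The piece can be given a coherent placement with the following properties.
\begin{enumerate}
\item[(i)] It agrees with the placement of $\uu_n$ at every level that is at least the smaller of the labels of the extremities.
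\item[(ii)] The probability that the resulting mobile is a given mobile $\mathfrak t$ with $m$ polygons is at most $C(mn)^{-1/2}\,\mathbb P_m(\mathfrak t)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $j$ be a level as in (i). At most one extremity has a label larger than $j$. So the surface $\Sigma_j$ of the piece is attached to the rest of the surface $\Sigma_j$ of $\uu_n$ at one white vertex at most. Each loop of level $j$ of the piece is therefore a loop of $\uu_n$, except possibly one, which becomes an arc of a loop of $\uu_n$ when opened at this vertex. The loops of these levels thus inherit independent uniform orientations. We orient the lower loops with new coins.

It remains to prove (ii) for frames. A piece with $m$ polygons has weight $12^{-m}$, and the number of rooted plane frames with $m$ polygons is $\frac{2\cdot3^m}{m+1}\binom{2m}m\asymp12^mm^{-3/2}$. There are at most $m$ choices for the second extremity. Hence the pieces that give a fixed rooted frame have total weight at most $Cm^{-1/2}$ times its probability. Finally, by \eqref{compl} below, the ways of completing a given piece into a marked frame on $S$ have weight at most $Cn^{-1/2}$ times the total weight.
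\end{proof}

Each piece thus encodes a plane quadrangulation. By Lemma~\ref{dom}(ii), its number of faces is of order $n$ and its rescaled functions are tight. Extracting further, we assume that all these functions converge almost surely, for all $A$ and all pieces. We also assume that the times at which the contour passes the nodes converge. The limits are described as follows.

Let $A$ be admissible. The planted trees attached at the nodes take negligible time, since they are a tight number among order $\sqrt n$ exchangeable trees. So $\bS$ is a union of arcs with disjoint interiors, two for each edge of $R_A$. None is reduced to a point, because $\delta$ is continuous. Gluing the two arcs of an edge at their endpoints, after reversing one of them if the edge is twisted, gives the circle $\bS'$ of its piece. We denote by $(Z',\delta',D')$ the limiting functions on $\bS'$, and use primes for all derived objects. Up to an additive constant, $Z'=Z$.

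The bound of Lemma~\ref{dom}(ii) passes to the limit. Hence, after scaling, the law of $(Z',\delta',D')$ is absolutely continuous with respect to that of the planar limit. By Lemma~\ref{reroot} and Proposition~\ref{sphere}, we obtain that $D'=D'^{\,*}$ and that items (i)--(iii) of Proposition~\ref{sphere} hold in every piece. We may take either extremity as the time $0$. Since $\delta_n$ is the graph distance in the union of the pieces, we deduce the following.

\begin{lem}\label{struct}
Almost surely, for every admissible $A$, we have $s\approx t$ if and only if $s\approx't$ in some piece, or $s$ and $t$ are endpoints of arcs at the same node. A time with a nontrivial $\approx$-class is not an increase point of $Z$.
\end{lem}

In particular, no time has a nontrivial class for both $\approx$ and $\sim$. The union of these two relations is therefore a closed equivalence relation. Let $Y$ be the quotient, a compact metrizable space, and let $\pi:\bS\to Y$ be the projection. Both $D$ and $D^*$ are continuous pseudo-metrics on $Y$.

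\section{The topology of the quotient}\label{topo}

\begin{prop}\label{homeo}
Almost surely, $Y$ is homeomorphic to $S$.
\end{prop}

As in \cite{LGP}, we represent equivalence classes by convex sets. A continuous function $g$ on the unit circle defines a relation $\sim_g$, in the same way as $Z$ defines $\sim$.

\begin{lem}\label{hull}
The convex hulls of the classes of $\sim_g$ partition the closed unit disk. The resulting map from the disk to the space of classes is continuous.
\end{lem}

\begin{proof}
If two chords with equivalent endpoints cross, then all four endpoints are equivalent. So distinct classes have disjoint hulls.

Let $w$ be a point of the open disk. Consider the arcs $[a,a']$ with $g(a)=g(a')=\min_{[a,a']}g$ whose hull contains $w$. The full circle, cut at a minimum of $g$, is one of them. Take one of minimal length, and suppose that $w$ is not in the hull of the class of $a$. Then $w$ lies strictly beyond the chord joining two consecutive points of this class in $[a,a']$. By minimality these points are $a$ and $a'$, so $g>g(a)$ on $(a,a')$. An excursion interval of $g$ above a slightly higher level then contradicts minimality.

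Continuity holds because $\sim_g$ is closed and every point of a hull lies in a triangle with equivalent vertices.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{homeo}]
Fix an admissible $A$. For each edge of $R_A$, place its two arcs on a round circle, in the order in which they occur in $\bS'$. Leave a space between them at each node of degree $3$, and none at a leaf. We call their convex hull the \emph{strip} of the edge. At each node of degree $3$, glue the three short sides of the incident strips to a triangle, as the scheme prescribes. The result is a thickening of the scheme, with boundary $\bS$. Gluing a round disk along $\bS$ gives the surface $S$.

We partition this disk with Lemma~\ref{hull}, applied to $Z$. We partition each strip with Lemma~\ref{hull}, applied to the function coding the tree of the piece, extended by constants over the spaces. The short sides are the hulls of the classes of the extremities, and we merge them with the triangles. This defines a continuous surjection $S\to Y$. By Lemma~\ref{struct}, each fiber is a single convex hull or a triangle, hence a point, an arc or a closed disk.

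The fibers thus form an upper semicontinuous decomposition of $S$ into cell-like sets. For every closed surface, the quotient by such a decomposition is homeomorphic to the surface. This is the extension of Moore's theorem due to Roberts and Steenrod \cite{RS}; see also \cite[Section 25]{Dav}.
\end{proof}

\section{Identification of the metric}\label{ident}

We now fix a realization for which all the almost sure properties above hold. We have to bound from below the lengths of paths in $\m_n$. Lengths are rescaled like $D_n$, and we pass to subsequences freely. Consider paths of $\m_n$ whose lengths tend to $r$ and whose endpoints converge to points $z,z'$ of $Y$. We call such a sequence of paths \emph{correct} if
\[
D^*(z,z')\le r,\qquad\text{and}\qquad z=z'\ \text{ when }r=0.
\]

\subsection{Exceptional points}

A point of $Y$ is \emph{exceptional} if it is a node of some $R_A$, a local minimum of the labels along an edge of some $R_A$, or the image of a local minimum of $Z$ on $\bS$. There are countably many exceptional points. For the second kind, this holds because the labels along edges are Brownian. For the third kind, all the times at which $Z$ is minimal on a given rational arc are $\sim$-equivalent. Note also that a $\sim$-class with three or more elements contains a local minimum of $Z$.

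\begin{lem}\label{choice}
If $\pi(s)$ is not exceptional, then the $\approx$-class of $s$ lies in the interior of the arcs of a piece that has an extremity with label smaller than $Z(s)$.
\end{lem}

\begin{proof}
Suppose first that $s$ codes a point of some $R_A$, with $A$ admissible. This point is interior to an edge and is not a local minimum along it. By Lemma~\ref{tight}(ii), some mark $U_a$ is grafted on this edge at a point with smaller label. The edge of $R_{A\cup\{a\}}$ that contains our point is suitable.

Otherwise, fix an admissible $A$. The point coded by $s$ is at positive $\delta$-distance from $R_A$. Since $s$ is not a local minimum of $Z$, there is a mark $U_a$ with $Z(U_a)<Z(s)$ such that $\delta(s,U_a)$ is smaller than this distance. Then $s$ hangs from the new edge of $R_{A\cup\{a\}}$, which ends at $U_a$.
\end{proof}

\subsection{Key lemma}

\begin{lem}\label{key}
Suppose that $\pi(s)$ is not exceptional, and let $K$ be the $\approx$-class of $s$. Then $K$ has an open neighborhood $O$ in $\bS$ such that every sequence of paths whose edges all join corners with times in $O$ is correct.
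\end{lem}

\begin{proof}
Take the piece given by Lemma~\ref{choice}. The set $K$ is finite. Around each of its points, choose a small arc $[\alpha,\omega]$, and let $J$ be the union of these arcs. We require that $J$ lie in the interior of the arcs of the piece, and that $Z$ be larger on $J$ than the label of the lower extremity. There are two cases.

\emph{Case 1: $s$ is not an increase point.} By Lemma~\ref{struct}, no point of $K$ is. We choose each arc so that $Z(\alpha)$ and $Z(\omega)$ are smaller than $Z(s)$. By Proposition~\ref{sphere}(i), the zero set of $D'(s,\cdot)$ is $K$.

\emph{Case 2: $s$ is an increase point.} Then $K=\{s\}$. As $\pi(s)$ is not exceptional, $s$ is an increase point on one side only, say the right. For the same reason, $Z>Z(s)$ just to the right of $s$. We choose $Z(\alpha)<Z(s)$ and $Z>Z(s)$ on $(s,\omega]$. By Proposition~\ref{sphere}(i), the zero set of $D'(s,\cdot)$ meets $J$ only at $s$.

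Take $\eta>0$ with $10\eta$ smaller than all the numbers $|Z(\alpha)-Z(s)|$ and $|Z(\omega)-Z(s)|$. Set $W=\{w\in\bS':D'(s,w)\le4\eta\}$. By compactness, we may take $\eta$ so small that $W\subset J$ in Case 1, and that no point of $W\cap J$ is $\approx'$-equivalent to a point outside $J$ in Case 2. Let $O$ be a neighborhood of $K$, with closure in $J$, on which $D'(s,\cdot)\le\eta$.

\emph{Step 1: the paths are planar.} An edge between corners in $O$ spans an arc on which $Z_n\ge Z(s)-\eta-o(1)$. This arc avoids the points $\alpha$, and also the points $\omega$ in Case 1. Hence it lies in $J$. By Lemma~\ref{dom}(i), the same arc occurs in the contour of the piece, so the edge belongs to the plane quadrangulation of the piece. Consequently, if the times of the endpoints of our paths tend to $u$ and $u'$, then $D'(u,u')\le r$.

\emph{Step 2: $D^*(u,u')\le D'(u,u')$.} We have $D'(u,u')\le2\eta$. Consider a sequence of times as in the definition of $D'^{\,*}(u,u')$, with total cost less than $3\eta$. All its terms lie in $W$. We define $\phi:W\to J$ by $\phi(w)=w$ if $w\in J$. If $w\notin J$, which happens only in Case 2, we let $\phi(w)$ be the last time in $[\alpha,\omega]$ at which $Z$ equals $Z(w)$. By the choice of $\eta$, the relation $w\approx'w'$ implies $\phi(w)\approx\phi(w')$. We claim that
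\begin{equation}\label{phi}
D^\circ(\phi(w),\phi(w'))\le D'^{\,\circ}(w,w')
\qquad\text{for $w,w'\in W$ with $D'^{\,\circ}(w,w')\le3\eta$.}
\end{equation}
Indeed, on the arc of $\bS'$ that realizes $D'^{\,\circ}(w,w')$, we have $Z\ge Z(s)-7\eta$. So this arc avoids the points $\alpha$, and the points $\omega$ in Case 1. If $w,w'\in J$, it lies in $J$, and \eqref{phi} follows. If $w,w'\notin J$, the left side of \eqref{phi} is $|Z(w)-Z(w')|$. If $w\in J$ and $w'\notin J$, the arc contains $[w,\omega]$. Since $Z\ge Z(w')$ on $[\phi(w'),\omega]$, the minimum of $Z$ between $w$ and $\phi(w')$ is at least its minimum on the arc. This proves \eqref{phi}. Applying $\phi$ to the whole sequence gives $D^*(u,u')\le D'(u,u')\le r$.

Finally, if $r=0$, then $u\approx'u'$ or $u\sim'u'$ by Proposition~\ref{sphere}(i). By \eqref{phi}, $\pi(u)=\pi(u')$.
\end{proof}

\subsection{Proof of Theorem \ref{quad}}

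Fix a metric $d_Y$ for the topology of $Y$. We place each vertex of $\m_n$ in $Y$, at the image of the time of one of its white corners. For $v^\bullet$, we use a white corner with minimal label. Limits of pairs of corners of one white vertex are $\approx$-equivalent, and limits of the two ends of an edge are $\sim$-equivalent. So the choice of the corner matters only up to $o(1)$, and the steps of a path have $d_Y$-length $o(1)$, uniformly. An open subset of $Y$ is \emph{good} if every sequence of paths that stays in it is correct.

\begin{lem}\label{good}
Every point $z$ that is not exceptional has a good neighborhood.
\end{lem}

\begin{proof}
If $O\supset\pi^{-1}(z)$ is open, then paths that stay close enough to $z$ eventually avoid $v^\bullet$ and have all their white corners in $O$. If $\pi^{-1}(z)$ is an $\approx$-class, Lemma~\ref{key} concludes.

Otherwise, $\pi^{-1}(z)=\{s,t\}$ with $s\sim t$, and both times fall in Case 2. Take the neighborhoods $O_s$ and $O_t$ of Lemma~\ref{key}, and let $[\alpha,\omega]$ be the arc used for $s$. We shrink them so that $O_t$ is disjoint from $[\alpha,\omega]$ and at positive $\delta$-distance from $O_s$. Each vertex of our paths then has all its white corners in $O_s$ or all in $O_t$. If no edge joins $O_s$ to $O_t$, Lemma~\ref{key} applies.

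If there are such edges, cut the paths at the first and at the last one. The initial and final parts are correct by Lemma~\ref{key}. Let $u,u'$ be the limits of the ends in $O_s$ of these two edges. Each edge spans an arc that avoids $\alpha$ and reaches $O_t$, hence contains $\omega$. So $Z\ge Z(u)$ on $[u,\omega]$ and $Z\ge Z(u')$ on $[u',\omega]$, which gives $D^\circ(u,u')=|Z(u)-Z(u')|$. Labels change by $1$ along each edge, so this number is at most the limiting length of the middle part. The middle part is thus correct too, and so is the whole sequence.
\end{proof}

Let $B$ be the set of points with no good neighborhood. It is compact and countable.

We first show that $D$ separates the points of $Y$. Suppose that $z\ne z'$ and $D(z,z')=0$. Take paths of $\m_n$ with lengths tending to $0$ and endpoints tending to $z$ and $z'$. Choose $a\in(0,d_Y(z,z'))$ outside the countable set $d_Y(z,B)$. Along a subsequence, the paths pass within $o(1)$ of a point $z''$ with $d_Y(z,z'')=a$. This point has a good neighborhood. Follow the paths from near $z''$ until they leave a small ball contained in this neighborhood. We obtain paths with vanishing lengths and distinct limiting endpoints, a contradiction.

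Thus $D$ is a continuous metric on the compact space $Y$, and it induces the topology of $Y$. Now let $z,z'\in Y$ and $r=D(z,z')$. Geodesics of $\m_n$ with endpoints tending to $z$ and $z'$ converge, along a subsequence, to a $D$-geodesic $\wp:[0,r]\to Y$. The function $t\mapsto D^*(z,\wp(t))$ is continuous. It is $1$-Lipschitz near every $t$ such that $\wp(t)\notin B$. As $\wp$ is injective, the remaining times form a countable set. A continuous function that is locally $1$-Lipschitz off a countable set is $1$-Lipschitz. Hence $D^*(z,z')\le r$.

With Lemma~\ref{reroot}, this gives $D=D^*$. It follows that $\cX_S$ is homeomorphic to $Y$, and Proposition~\ref{homeo} completes the proof. \qed

\section{Remaining proofs}\label{rest}

We return to an arbitrary regular critical $q$ and an arbitrary surface.

\subsection{Proof of Lemma \ref{flag}}

Set $w_h=q_{2h}\binom{2h-1}hx_c^{h-1}$, so that $\sum_hhw_h=b(x_c)+x_cb'(x_c)=1$. The block of an ordinary link has degree $2h$ with probability proportional to $(h-1)w_h$, and the mean of $h$ under this law is $\tht$. Given $h$, the numbers of up steps between consecutive down steps form a uniform composition of $h$ into $h$ nonnegative parts. The levels of two slots whose down steps are $i$ apart thus differ by a centered variable with variance $2i(h-i)/(h+1)$. The average over $1\le i\le h-1$ is $h/3$, so $v=\tht/3$.

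The flag links of degree $2h$ have total weight $q_{2h}(2h-1)\binom{2h-2}{h-1}x_c^{h-1}=hw_h$, and these weights sum to $1$. Such a link has $h-1$ free slots. Its label increment is the value of a simple bridge with $2h-2$ steps at a uniform time in $\{0,\dots,2h-2\}$. This variable is symmetric with variance $(h-1)/3$, and it can equal $0$ or $1$ when $h\ge2$. Hence $v'=\tht'/3$. \qed

\subsection{The size of a forest}

The \emph{size} of a planted tree is its number of white vertices, half the total degree of its polygons, or its number of polygons, according to the chosen notion. List the white vertices of a sequence of independent planted trees in depth-first order, each with the blocks it carries. Their contributions to the size are i.i.d., with exponential moments. Let $1/\mu$ be their mean. Outside an event of probability at most $Ce^{-cn}$, the first $M$ vertices contribute $M/\mu\pm\eps\max(M,n)$, for all $M$.

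A planted tree has more than $M$ white vertices with probability equivalent to $(2/(\pi\tht M))^{1/2}$. So its size exceeds $n$ with probability equivalent to $(2/(\pi\tht\mu n))^{1/2}$. Let $P_N(m)$ be the probability that $N$ independent planted trees have total size $m$, and let $d$ be the span of the law of the size. Gnedenko's local limit theorem for stable laws \cite[\S50]{GK} gives $P_N(m)\le C(1+N)^{-2}$ and
\begin{equation}\label{llt}
P_N(m)\sim C\,Nm^{-3/2}\exp\Big(-\frac{N^2}{2\tht\mu m}\Big)
\end{equation}
uniformly for $N\asymp\sqrt m$ and $m$ in the attainable class modulo $d$. Apply the first bound to half of the trees, and require that no tree of the other half be larger than $n$. This yields
\begin{equation}\label{up}
P_N(m)\le C(1+N)^{-2}e^{-cN/\sqrt n},\qquad m\le n.
\end{equation}

The sizes of all maps on $S$ with positive weight are congruent modulo $d$. Indeed, by Euler's formula, the size is a constant plus the sum over the faces of $(p-2)/2$, $p/2$ or $1$, where $p$ is the degree. The faces of any simple block with a slot contribute a multiple of $d$, since the block can be added to a planted tree. Now group the faces of the map into single even faces and pairs of odd faces. Each group can be made into such a block, except a pair of faces of degree $1$. That pair can be added to a suitable block by making two more of its sides flat. So every group contributes a multiple of $d$.

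\subsection{Proof of Proposition \ref{red}}

We work with the measure that gives a coherent mobile on $S$ of size $n$, with $k$ marked white vertices, its weight times $2^{-\lambda}$. The law we want has density proportional to $|V|^{-1}(|V|-1)^{-k}$ with respect to it. We will see that this factor is asymptotically constant.

\emph{Step 1: an upper bound.} Fix the shape of $R_k$, that is, its graph of nodes and chains, the types of these, and the twists. There are finitely many shapes. Let $E$ be the number of chains and $\beta'\le\beta$ the number of independent cycles. Fix a spanning tree $\mathcal T$ of the shape, and the numbers $\mathbf n=(n_e)$ of links in the chains. Write $|\mathbf n|=\sum_e n_e$.

We include in a white node the erased blocks that it carries. With a factor $x_c$ per free slot, each type of node has finite total weight, and its total degree has exponential moments. For a block with cycles, this follows by opening at most $\beta$ flags and closing the freed sides with a fixed odd polygon, which gives a simple block. For even $q$, allowing a bounded number of flags in a polygon costs a factor polynomial in its degree.

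Up to a constant, the weight of the frames with given shape and given $\mathbf n$ is therefore a probability. We sample the nodes, the links and one planted tree per free slot independently. We then require that the labels close up along the cycles and that the total size be $n$. Given the nodes and the chains of $\mathcal T$, the label increment of every other chain is prescribed, which has probability at most $C(1+n_e)^{-1/2}$. The number $N$ of free slots is at least $c|\mathbf n|$ outside an event of probability $Ce^{-c|\mathbf n|}$. By Lemma~\ref{coins} and \eqref{up}, the weight of the corresponding mobiles is at most
\begin{equation}\label{W}
C(1+|\mathbf n|)^{-2}e^{-c|\mathbf n|/\sqrt n}\prod_{e\notin\mathcal T}(1+n_e)^{-1/2}.
\end{equation}
Set $a=E/2-\beta'/4-1$. The sum of \eqref{W} over $\mathbf n$ is $O(n^a)$ if $a>0$, and $O(\log n)$ otherwise.

By exponential moments, three further events have weight smaller than any power of $n$. The first is that the nodes and links have total size larger than $n^{3/4}$. The second is that $\big||V|-\mu n\big|>\eps n$. The third is that some block has total degree larger than $\log^2n$.

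\emph{Step 2: generic shapes dominate.} We have $E=3(\beta'-1)+\sum(3-\deg)$, the sum being over the nodes. Only special nodes have degree less than $3$, and there are at most $k+1+\beta-\beta'$ of them. Hence
\[
a\le\tfrac54\beta'+(\beta-\beta')+k-\tfrac32\le a_k:=\tfrac54\beta+k-\tfrac32,
\]
and $a=a_k$ only for generic shapes. Note that $a_k>0$. By \eqref{W}, the generic terms in which some $n_e/\sqrt n$ lies outside $[\eps,1/\eps]$ contribute a fraction of $n^{a_k}$ that vanishes with $\eps$.

\emph{Step 3: the weight of a scheme.} Fix a $k$-scheme $\s$. If $q$ is even, fix also the set $H$ of its edges that are flag chains. It is a disjoint union of cycles, and is empty for bipartite maps. Orient each vertex of $\s$, direct each edge, and number the three half-edges at each vertex of degree $3$ in cyclic order. A mobile with scheme $\s$ is then described in exactly one way by oriented nodes with numbered legs, oriented links, planted trees and a coherent placement. The twists are dictated by $\s$. There are three constraints: the labels close up, the size is $n$, and the legs of each node of degree $3$ are in the cyclic order $1,2,3$.

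Only the last constraint involves the placement. At a white node, it is decided by the frame. At a block, the three legs branch in one polygon, from three hills. If none of these hills separates the other two, the order is again decided by the frame. Otherwise exactly one does, and the order is reversed when its band moves to the other end. Let $\rho\in\{0,\frac12,1\}$ be the probability that the order at a given node is right. If the deciding hills have distinct levels, Lemma~\ref{coins} shows that the constraint holds with probability $\prod\rho$, whatever the rest of the frame. Coincidences between these levels have negligible weight, by the local limit theorem below used with $1$ in place of $\prod\rho$.

We absorb the factors $\rho$ into the nodes. In an ordinary chain, a block weighs $x_c^{-2}$ and a white vertex weighs $x_c^2$. The chain therefore weighs the product of a factor $x_c^{-1}$ for each end at a white node and $x_c$ for each end at a block. We absorb these factors too. Exchanging two legs turns $\rho$ into $1-\rho$. So a node with three ordinary legs has total weight
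\[
\tfrac12\big(2x_c^3\cdot x_c^{-3}+b''(x_c)\,x_c^3\big)=\tht/2.
\]
A node on $H$ is a flag link with a distinguished free slot, and has total weight $\frac12(\tht'/x_c)\,x_c=\tht'/2$. The leaves contribute a constant independent of $\s$ and $H$.

Now let $n_e\asymp\sqrt n$ for all $e$. Put $\tht_e=\tht'$ for $e\in H$ and $\tht_e=\tht$ otherwise, and set $\sigma_e=\tht_en_e/(2\sqrt{\tht\mu n})$. Outside an event of probability smaller than any power of $n$, we have $N\sim2L\sqrt{\tht\mu n}$, and the planted trees must have total size $m\sim n$. This value $m$ is in the attainable class modulo $d$, because filling the free slots with single vertices also gives a map on $S$. By \eqref{llt},
\[
P_N(m)\sim Cn^{-1}Le^{-2L^2}.
\]

The labels along the chains are independent aperiodic centered random walks. By Lemma~\ref{flag} and the choice of $\gamma$, the rescaled increment along $e$ has variance $\sigma_e+o(1)$. The label shifts inside the nodes are tight. The local limit theorem gives the factors $p_{\sigma_e}(l_{e^+}-l_{e^-})$, and the walks conditioned on their endpoints converge to Brownian bridges. Turning the sum over $n_e$ into an integral over $\sigma_e$ gives a factor proportional to $1/\tht_e$. Since $H$ has as many vertices as edges, these factors cancel the dependence of the node weights on $H$.

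We conclude that the weight is asymptotic to $Cn^{a_k}$ times the measure \eqref{law}, with $C$ independent of $\s$ and $H$. Every scheme has $2^\beta$ possible sets $H$. Together with Steps 1 and 2, this proves the proposition. \qed

\medskip
We record the bound used in Lemma~\ref{dom}, where $\beta\ge1$. Fix an edge with distinct ends and its piece, and choose $\mathcal T$ containing this edge. Step 1 applies to the rest of the frame, with one summation variable less. As $a_k>1/2$, we obtain, uniformly in the piece,
\begin{equation}\label{compl}
\text{weight of the completions}\le Cn^{a_k-1/2},\qquad\text{total weight}\ge cn^{a_k}.
\end{equation}

\subsection{Proof of Lemma \ref{tight}}

We begin with (ii). Write $L_i$ for the total length of $R_i$ in the limit. By \eqref{law}, $R_{i+1}$ is obtained by grafting a segment at a uniform point of the contour of $R_i$. The law of its length depends only on $L_i$. Given $R_k$ and the sequence $(L_i)$, an arc of length $\eps$ in the contour of $R_k$ receives none of the marks $k+1,\dots,j$ with probability at most $\exp(-(j-k)\eps/(2L_j))$. By homogeneity, $L_j$ has a density proportional to $L^{5\beta/2+2j-1}e^{-2L^2}$, so $L_j$ is of order $\sqrt j$. This proves (ii).

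For (i), condition on the nodes and links of $R_2$. With high probability, the rest of the frame is a forest of $N\asymp\sqrt n$ planted trees conditioned to have a given total size $m\sim n$. By \eqref{llt} and \eqref{up}, the law of each half of this forest has a bounded density with respect to the unconditioned law. So we may establish the next two properties for $O(\sqrt n)$ independent planted trees. Neither property depends on the placement.

\emph{Tall subtrees are large.} The rescaled height function of a critical Galton--Watson forest with finite variance converges to reflected Brownian motion \cite[Section 1]{LG05}. Hence, with probability close to $1$, the forest has $O(n)$ vertices and height at most $M\sqrt n$, and every subtree of height at least $\eps\sqrt n$ has at least $\eta n$ vertices. Here $M$ is large and $\eta$ is small. There are then boundedly many such subtrees rooted at generations that are multiples of $\lceil\eps\sqrt n\rceil$. For $j$ large, each of them contains one of the first $j$ marks with high probability. Every vertex of $\cG$ is then within $\delta_n$-distance $C\eps$ of $R_j$.

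\emph{Labels are equicontinuous.} Call \emph{$i$-segment} an ancestral segment that goes from a generation multiple of $2^i$ to the next such generation, and whose top has descendants $2^i-1$ generations later. Fix $\Lambda>0$ and set $h_i=\Lambda n^{1/4}(2^i/\sqrt n)^{1/8}$. Under the many-to-one formula, the label increments along a line of descent are independent copies of $X$. A tree reaches height $2^i-1$ with probability at most $C2^{-i}$. By a sixth moment bound, the expected number of $i$-segments below height $M\sqrt n$ with label increment larger than $h_i$ in absolute value is at most
\[
C\sqrt n\cdot\frac{M\sqrt n}{2^i}\cdot\frac{2^{3i}}{h_i^6}\cdot2^{-i}=CM\Lambda^{-6}\Big(\frac{2^i}{\sqrt n}\Big)^{1/4}.
\]
The sum over the $i$ with $2^i\le M\sqrt n$ is small when $\Lambda$ is large. An ancestral segment of $r$ generations is a union of $i$-segments with $2^i\le r$, using a bounded number for each $i$. So, with probability close to $1$, its label increment is at most $C\Lambda n^{1/4}(r/\sqrt n)^{1/8}$. The labels on $R_2$ converge uniformly, and they vary by at most $\log^2n$ within a block. Thus $Z_n$ is asymptotically equicontinuous with respect to $\delta_n$, in probability.

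To conclude, choose $j$ so that every vertex of $\cG$ is within $\eps$ of $R_j$ with high probability. By (ii) and Proposition~\ref{red}, for $k$ large, the first $k$ marks hang from an $\eps$-dense set of points of the contour of $R_j$, with high probability. Every $k$-arc then hangs from an arc of this contour of length at most $2\eps$, so its $\delta_n$-diameter is at most $4\eps$. Equicontinuity bounds the oscillation of $Z_n$. \qed

\end{document}
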